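\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\En}{\mathcal E}
\newcommand{\vep}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{\bf Universality of the random energy model and hardness of ground states in spin glasses with pair interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that zero-field Ising spin glasses with i.i.d.\ symmetric pair couplings simulate Derrida's random energy model. For every coupling law with finite variance, the Gaussian law included, there is a finite graph whose ground-state energies under the $2^{n-1}$ boundary conditions on $n$ marked vertices are, after centering and scaling, as close as we wish to independent Gaussian variables. As an application, we obtain graphs of bounded degree on which near-ground states have an overlap gap and stable algorithms fail, in contrast to the Sherrington--Kirkpatrick model. Assuming that Goldreich's function with random predicates is exponentially hard to invert, we also prove average-case versions of Barahona's theorem. Ground states on graphs of bounded degree admit no subexponential approximation scheme, and exact ground states with Gaussian couplings on subgraphs of the $L\times L\times L$ lattice need $2^{\Omega(L^2)}$ operations, which matches the transfer matrix method.

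\medskip
\noindent\emph{Keywords:} Edwards--Anderson model; Random energy model; Universality; Overlap gap; Superconcentration; Average-case complexity

\noindent\emph{Mathematics Subject Classification:} 82D30, 60K35, 82B44, 68Q17
\end{abstract}

\tableofcontents

\section{Introduction}
This paper asks how rough the energy landscape of a spin glass can be when the interactions are between pairs, the couplings are i.i.d.\ and symmetric, and the only freedom is the choice of the graph. We show that it can be as rough as that of the random energy model, whatever the law of the couplings.

Throughout, $\nu$ is a symmetric probability law on $\mathbb R$ with finite, nonzero variance. For a finite simple graph $G$, let $(J_{uv})$ be independent with law $\nu$, and define the Edwards--Anderson Hamiltonian
\begin{equation}\label{def:H}
H_G(\sigma)=\sum_{uv\in E(G)}J_{uv}\sigma_u\sigma_v,\qquad \sigma\in\{-1,1\}^{V(G)}.
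\end{equation}
Gibbs weights are proportional to $e^{\beta H_G}$, so ground states are maximizers. We call $\sigma$ \emph{$\vep$-optimal} if $H_G(\sigma)\ge\max H_G-\vep|V(G)|$. We write $\Sigma_N=\{-1,1\}^N$ and $[N]=\{1,\dots,N\}$.

In mean-field models the law of the couplings matters little. Two moments determine the limiting free energy, by Carmona and Hu \cite{CH} and Chatterjee \cite{C05}. Auffinger and W.-K.~Chen \cite{AC} compared the Gibbs measures under further matching moments. Y.-T.~Chen \cite{YTC} showed that two moments suffice for the Ghirlanda--Guerra identities and for the spin distributions of generic models.

The order of the interaction matters a great deal. In the Sherrington--Kirkpatrick model, the support of the Parisi measure has no gap, at positive temperature \cite{Lo} and at zero temperature \cite{OA,HBC}. At positive temperature this measure is the limiting law of the absolute overlap \cite{AL}. The absence of a gap is what allows Montanari's algorithm \cite{Mo} to reach the ground-state energy. See \cite{HCKO} for a fully polynomial algorithm, and \cite{EMS} for locally tree-like graphs of large degree. For interactions of even order $p\ge4$, near-ground states do have an overlap gap \cite{CGPR}, and large classes of algorithms fail \cite{GJW}. The limiting case $p\to\infty$ is Derrida's random energy model \cite{De}, in which distinct configurations have independent energies.

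These results leave room for the possibility that (\ref{def:H}) is gapless and easy to optimize on every graph. Barahona \cite{Ba} proved that finding ground states is NP-hard in three dimensions, and De las Cuevas and Cubitt \cite{DC} showed that Ising models simulate all classical spin systems. Both constructions, however, set the couplings by hand. With Gaussian couplings no value can be prescribed, and the frustration of every cycle is random. We know of no earlier overlap gap or hardness result for Gaussian pair couplings in zero field.

The first main result (Theorem~\ref{thm:rem}) shows that (\ref{def:H}) nevertheless simulates the random energy model. The proof works with the mean squared change of the ground-state energy when a set $S$ of boundary spins is flipped. For independent fields this is proportional to $|S|$, and for the random energy model it is constant. We show that $|S|^a$ can be obtained for every small $a>0$. The mechanism is that a chaotic maximizer makes the maximum superconcentrated, as in \cite{C14,DEZ}. A long chain of hidden spins, similar to the chaotic deep networks of \cite{Po}, produces one exponent $a<1$. Each exponent then produces a smaller one.

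The second main result (Theorem~\ref{thm:gap}) gives graphs of bounded degree on which near-ground states have an overlap gap. It follows that local algorithms, and more generally stable ones, miss the ground-state energy by an extensive amount.

The third main result (Theorem~\ref{thm:hard}) concerns all algorithms. It assumes that Goldreich's function \cite{Go} with random predicates is exponentially hard to invert. Under this hypothesis, $\vep$-optimal configurations cannot be found in subexponential time on graphs of bounded degree. Moreover, exact ground states with Gaussian couplings on subgraphs of a cube of side $L$ need $2^{\Omega(L^2)}$ operations, and the exponent $L^2$ is optimal.

The first two results are unconditional, whereas the third rests on an unproved cryptographic hypothesis. The graphs are built for the purpose, and the constants are not explicit. We prove nothing about the full cubic lattice or about random regular graphs.

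\paragraph{Organization of the paper.} Section~\ref{sec:rem} states the simulation theorem and reduces it to two propositions, which are proved in Section~\ref{sec:chaos}. The overlap gap is obtained in Section~\ref{sec:gap} and the hardness results in Section~\ref{sec:hard}. Section~\ref{sec:gauss} contains the three Gaussian estimates used in Section~\ref{sec:chaos}.

\section{Universality of the random energy model}\label{sec:rem}
A \emph{gadget} with terminal set $V$ is a finite simple graph $G$ that contains $V$ as a set of pairwise non-adjacent vertices. Its \emph{table} is the random function
\[
f(\eta)=\max\{H_G(\sigma):\sigma|_V=\eta\},\qquad \eta\in\{-1,1\}^V .
\]
Clearly $f(\eta)=f(-\eta)$. The following is our first main result.

\begin{thm}\label{thm:rem}
Let $n\ge2$ and $\delta>0$. There are a gadget with $n$ terminals and a constant $\kappa>0$ with the following property. The couplings can be realized jointly with a real random variable $c$ and with independent standard Gaussian variables $g(\eta)=g(-\eta)$, one for each pair $\{\eta,-\eta\}\subset\Sigma_n$, so that
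\[
\E\max_{\eta\in\Sigma_n}|f(\eta)-c-\kappa g(\eta)|\le\delta\kappa .
\]
\end{thm}

The free energy with boundary condition $\eta$ is within $\beta^{-1}|V(G)|\log2$ of $f(\eta)$. Hence it satisfies the same bound, with $2\delta$ in place of $\delta$, at all low enough temperatures.

Let $\eta^S$ denote $\eta$ with the spins in $S$ flipped. Changing the signs of all couplings at a terminal preserves their law. Therefore the increments of $f$ are centered, and the \emph{variogram}
\[
D(S)=\E\big(f(\eta)-f(\eta^S)\big)^2,\qquad S\subset V,
\]
does not depend on $\eta$. Let $\D(V)$ be the closure of the set of nonnegative multiples of variograms of gadgets. A centered Gaussian field on $\{-1,1\}^V$ is \emph{admissible} if it has a variogram in this sense and the variogram lies in $\D(V)$. Unused terminals can always be added.

\begin{lem}\label{lem:cone}
{\rm(1)} $\D(V)$ is a convex cone, and $g\eta_i\eta_j$ is admissible for a Gaussian variable $g$ and $i\ne j$.

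{\rm(2)} If $X$ is admissible, there are tables $f_k$ and constants $\kappa_k>0$ such that the increments of $f_k/\kappa_k$ converge jointly to those of $X$ in the Wasserstein distance $W_2$.

{\rm(3)} If $X(s,\eta)$ is admissible for the terminal set $U\cup V$, with $s$ indexed by $U$ and $\eta$ by $V$, then the variogram of $\eta\mapsto\max_sX(s,\eta)$ lies in $\D(V)$.
\end{lem}
\begin{proof}
When gadgets are glued along their terminals, tables and variograms add. Since $aD+a'D'$ is the limit of $M^{-1}(\lfloor Ma\rfloor D+\lfloor Ma'\rfloor D')$, the set $\D(V)$ is a convex cone. A path of length two from $i$ to $j$ has table $|J\eta_i+J'\eta_j|$. Its variogram is $4\E\min(J^2,J'^2)$ times the indicator that $S$ separates $i$ from $j$. This proves (1).

Suppose that $c_kD_k$ converges to the variogram of $X$, where $D_k$ comes from a gadget. Glue $M$ copies of this gadget and multiply the table by $(c_k/M)^{1/2}$. By the central limit theorem, the increments converge in $W_2$ to those of a Gaussian field with variogram $c_kD_k$. A diagonal choice gives (2).

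If the vertices of $U$ cease to be terminals, $f_k$ is replaced by $\max_sf_k(s,\eta)$. The increments of this maximum are Lipschitz functions of those of $f_k$, so (2) implies (3).
\end{proof}

From now on $V$ has a distinguished element $0$. Since admissible fields are even, we may fix $\eta_0=1$. A function $\Phi$ on $[0,T]$ is \emph{realizable} if, for every $V$ and all weights $t_i\ge0$, $i\in V\setminus\{0\}$, of total at most $T$, some $D\in\D(V)$ satisfies
\[
D(S)=\Phi(t(S))\quad\text{for all }S\subset V\setminus\{0\},\qquad\text{where }t(S)=\sum_{i\in S}t_i.
\]
For a power $t^a$ the value of $T$ is immaterial, and $t^1$ is realizable by Lemma~\ref{lem:cone}(1). The next lemma turns a polynomial saving into a smaller exponent. Here and below, $c$ and $C$ denote positive constants independent of $N$.

\begin{lem}\label{lem:mellin}
Let $a\in(0,1]$ and $\zeta\in(0,1]$. Suppose that for all large $N$ there are $T_N\in[N^{-1},1]$ and a continuous realizable function $\Phi_N$ on $[0,T_N]$ such that
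\begin{equation}\label{three}
\Phi_N(t)\le Ct^a,\qquad \Phi_N(t)\ge ct^a\ \text{ for }t\le cN^{-4/a},\qquad \Phi_N(t)\le CN^{-\zeta}T_N^a .
\end{equation}
Then $t^b$ is realizable for all $b\in(a-a\zeta/4,a)$.
\end{lem}
\begin{proof}
Fix weights of total at most $1$. The function
\[
S\longmapsto\int_0^{T_N}\Phi_N(u\,t(S))\frac{du}{u^{1+b}}=t(S)^b\int_0^{T_Nt(S)}\Phi_N(u)\frac{du}{u^{1+b}}
\]
is finite by the first bound in (\ref{three}), and it belongs to the closed cone $\D(V)$. Put $I_N=\int_0^{T_N}\Phi_N(u)u^{-1-b}du$. The second bound gives $I_N\ge cN^{-4(a-b)/a}$. By the third, for fixed $x\in(0,1]$, the part of $I_N$ coming from $[T_Nx,T_N]$ is $O(N^{-\zeta})=o(I_N)$. Divide by $I_N$ and let $N\to\infty$.
\end{proof}

\begin{prop}\label{prop:start}
The function $t^a$ is realizable for some $a\in(0,1)$.
\end{prop}

\begin{prop}\label{prop:iterate}
If $a\in(0,1)$ and $t^a$ is realizable, then so is $t^b$ for every $b$ with $a-a(1-a)^2/16<b<a$.
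\end{prop}

\begin{proof}[\bf Proof of Theorem~\ref{thm:rem}]
By the two propositions, the infimum of the realizable exponents is less than $1$ and cannot be positive. Take unit weights and let $a\to0$. Then $\D(V)$ contains the function equal to $1$ on all nonempty $S\subset V\setminus\{0\}$. Thus the field $g$ of the theorem is admissible. By Lemma~\ref{lem:cone}(2), for a suitable gadget and $\kappa$, the vector $(f(\eta)-f(\mathbf 1))_\eta/\kappa$ can be coupled with $(g(\eta)-g(\mathbf 1))_\eta$ so that their expected distance is at most $\delta$. Extend this coupling to the $J_{uv}$ and to $g$, and set $c=f(\mathbf 1)-\kappa g(\mathbf 1)$.
\end{proof}

\section{Chaotic maximizers and rough variograms}\label{sec:chaos}
In both proofs we build an admissible field $X(s,\eta)$ with $s\in\Sigma_N$, maximize over $s$, and apply Lemma~\ref{lem:mellin}. A Gaussian field on $\Sigma_N$ is \emph{stationary} if its law is invariant under flipping any coordinate. The lemmas on such fields quoted below are proved in Section~\ref{sec:gauss}.

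\begin{proof}[\bf Proof of Proposition~\ref{prop:start}]
Call a pair $(K,r)$ of stationary covariances on $\Sigma_N$ a \emph{channel} if $W(s)+\eta Y(s)$ is admissible, where $W,Y$ are independent with covariances $K,r$ and $\eta$ is one further terminal. Positive multiples of channels are channels. With $q(s,s')=s\cdot s'/N$, the pair $(0,Nq)$ is a channel by Lemma~\ref{lem:cone}(1).

\step{1} We construct channels whose correlations decay rapidly. Let $(K,r)$ be a channel with $r(s,s)=v$, let $\epsilon\in(0,1)$, and let $g$ be an independent standard Gaussian variable. The field $W(s)+\sigma Y(s)+\epsilon\sqrt v\,g\sigma\eta$ is admissible. Its maximum over the spin $\sigma$ is
\[
W(s)+\max\big(|Y(s)|,\epsilon\sqrt v|g|\big)+\eta\,\sgn(gY(s))\min\big(|Y(s)|,\epsilon\sqrt v|g|\big).
\]
The three fields here are uncorrelated, the last being odd in $g$. By Lemma~\ref{lem:cone}(3), we obtain a new channel $(K',r')$ with
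\[
K'(s,s)\le K(s,s)+2v,\qquad r'=v\tau\,k(r/v).
\]
To define $\tau$ and $k$, put $o(y,g)=\sgn(gy)\min(|y|,\epsilon|g|)$, and let $\xi,\xi'$ be standard Gaussian variables with correlation $\rho$, independent of $g$. Then $\tau=\E o(\xi,g)^2$ and $k(\rho)=\tau^{-1}\E o(\xi,g)o(\xi',g)$.

By the Hermite expansion, $k$ is an odd power series with nonnegative coefficients, $k(1)=1$, and
\[
k'(1)=\tau^{-1}\P(|\xi|<\epsilon|g|)=\frac{2\arctan\epsilon}{\pi\tau}.
\]
Set $\lambda=k'(1)/2$. As $\epsilon\to0$ we have $\tau\sim\epsilon^2$ and $\lambda\sim1/(\pi\epsilon)$. Fix $\epsilon$ so that
\[
\lambda\ge4,\qquad \tau\le1/2,\qquad \tau/2\ge\lambda^{-2.1}.
\]
Choose $y_0\in(0,1)$ such that $1-k(1-y)\ge\lambda y$ on $[0,y_0]$. By convexity there is $\vartheta\in(0,1)$ with $k(\rho)\le\vartheta\rho$ on $[0,1-y_0]$. Since $k$ is increasing and odd, the iterates $r_j=k^{\circ j}(q)$ satisfy
\begin{gather}
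1-r_{j+i}\ge\min\{\lambda^i(1-r_j),y_0\},\label{expand}\\
r_{j+i}\le\vartheta^i\quad\text{whenever }1-r_j\ge y_0.\label{contract}
\end{gather}
Starting from $(0,Nq)$, we get channels $(K_j,N\tau^jr_j)$ with $K_0=0$ and $K_j(s,s)\le4N$.

\step{2} We combine these channels and select one of them. Put
\[
L=\lfloor0.01\log_\lambda N\rfloor,\qquad P=\lambda^L,
\]
and let $\ell_*$ be the least multiple of $L$ with $\lambda^{\ell_*}\ge N$. Thus $P\asymp N^{0.01}$ and $\lambda^{\ell_*}\le N^{1.01}$. Multiply channel $0$ by $100$ and channel $j$ by $2^{-j}$ for $1\le j\le\ell_*+2L$. Attach independent copies of these channels to the terminal $0$. We obtain
\[
X=W+\sum_{j=0}^{\ell_*+2L}\sqrt{v_j}\,Z_j,\qquad v_0=100N,\qquad v_j=N(\tau/2)^j\ \ (j\ge1),
\]
where all the fields are independent, $Z_j$ has covariance $r_j$, and $W$ has variance at most $4N$. Let $s^*$ be the maximizer of $X$ and put
\[
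u_j=\E Z_j(s^*)/\sqrt{v_j}.
\]
We have $\E\max X\ge\E\max\sqrt{v_0}Z_0\ge7.9N$. The field $X-\sqrt{v_0}Z_0$ has variance at most $5N$, so its expected maximum is at most $2.7N$. Hence $u_0\ge1/20$.

Let $\ell$ be the largest multiple of $L$ in $[0,\ell_*]$ with $u_\ell\ge\lambda^{0.9\ell}/20$. Write $u=u_\ell$ and $v=v_{\ell+2L}$. For large $N$,
\begin{equation}\label{level}
u_{\ell+L}\le P^{0.9}u\ \text{ if }\ell<\ell_*,\qquad\qquad vu^2\ge\frac{N\lambda^{-0.3\ell}P^{-4.2}}{400}\ge N^{0.6}.
\end{equation}

\step{3} We show that a small perturbation in the direction $Z_\ell$ decorrelates the maximizer, as measured by $r_{\ell+2L}$. Let $A=N^{0.1}/u^2$, so that $A\le v\le v_\ell$. Let $Z^1,Z^2$ be independent copies of $Z_\ell$, independent of everything else, and let $s^i$ maximize $X+\sqrt AZ^i$. By Lemma~\ref{lem:level},
\begin{equation}\label{mu}
\mu:=\E Z^i(s^i)\in\big[N^{0.05}/\sqrt2,\,N^{0.05}\big],\qquad \Var Z^i(s^i)\le1.
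\end{equation}
Consider the ball $B=\{s:1-r_\ell(s,s^1)\le y_0/(4P)\}$. We claim that
\begin{equation}\label{ball}
\P(s^2\in B)\le CN^{-0.001}.
\end{equation}
Define
\[
\Gamma=\max_{s\in B}\big[X(s)+2\sqrt A\,(Z^2(s)-Z^2(s^1))\big]-\max X .
\]
On the event $s^2\in B$ we have
\begin{align*}
X(s^2)+2\sqrt AZ^2(s^2)&\le\max X+\Gamma+2\sqrt AZ^2(s^1),\\
X(s^2)+\sqrt AZ^2(s^2)&\ge\max X+\sqrt AZ^2(s^*).
\end{align*}
Subtracting gives
\begin{equation}\label{subtract}
Z^2(s^2)\le\Gamma/\sqrt A+2Z^2(s^1)-Z^2(s^*).
\end{equation}
The variables $Z^2(s^1)$ and $Z^2(s^*)$ are standard Gaussian, so it remains to bound $\Gamma_+$.

If $\ell=\ell_*$, then $B=\{s^1\}$ by (\ref{expand}), because $1-q\ge2/N$ off the diagonal. In this case $\Gamma\le0$.

Suppose $\ell<\ell_*$. Since $\sqrt{1-r_\ell}$ satisfies the triangle inequality, $1-r_\ell\le y_0/P$ on $B\times B$. By (\ref{expand}), $1-r_\ell\le(1-r_{\ell+L})/P$ there. Let $Z'$ be an independent copy of $Z_{\ell+L}$. The Sudakov--Fernique inequality, applied conditionally on $(X,Z^1)$, gives
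\[
\E[\Gamma\mid X,Z^1]\le\E\big[\max\big(X+2\sqrt{A/P}\,Z'\big)\,\big|\,X\big]-\max X .
\]
The right-hand side is nonnegative. By Lemma~\ref{lem:level} and (\ref{level}), its mean is at most $2Au_{\ell+L}/P\le2AuP^{-0.1}$. The conditional variance of $\Gamma$ is at most $A$, by the Gaussian Poincar\'e inequality.

In both cases, therefore, $\E\Gamma_+/\sqrt A\le2N^{0.05}P^{-0.1}+1$. By (\ref{mu}), the left side of (\ref{subtract}) is below $\mu/2$ with probability at most $4/\mu^2$. By Markov's inequality, the right side exceeds $\mu/2$ with probability at most $C(P^{-0.1}+1/\mu)$. This proves (\ref{ball}).

If $s^2\notin B$, then $1-r_{\ell+L+1}(s^1,s^2)\ge y_0$ by (\ref{expand}) and $\lambda\ge4$. Then (\ref{contract}) gives $r_{\ell+2L}(s^1,s^2)\le\vartheta^{L-1}$. Write $Y=\sqrt v\,Z_{\ell+2L}$ and $W^*=X-Y$. By Lemma~\ref{lem:super} and (\ref{level}),
\begin{equation}\label{super}
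\E\Var(\max X\mid W^*)\le2v\big(\vartheta^{L-1}+CN^{-0.001}\big)+2A(\mu^2+1)\le CvN^{-\zeta}
\end{equation}
for some $\zeta\in(0,1)$ independent of $N$.

\step{4} We now attach the terminals. Given weights of total at most $1$, put $t_0=1-\sum_{i\ne0}t_i$. Replace channel $\ell+2L$ by independent copies of it, multiplied by $t_i$ and attached to the terminals $i\in V$. This gives the admissible field
\[
X(s,\eta)=W^*(s)+\sum_{i\in V}\sqrt{t_i}\,\eta_iY_i(s),
\]
where the $Y_i$ are independent copies of $Y$. For $t=t(S)$, the two fields $X(\cdot,\eta)$ and $X(\cdot,\eta^S)$ have the joint law of
\[
X_\pm=W^*+\sqrt{1-t}\,Y''\pm\sqrt t\,Y',
\]
with independent copies $Y',Y''$ of $Y$. By Lemma~\ref{lem:cone}(3), the function
\[
\Phi_N(t)=v^{-1}\,\E(\max X_+-\max X_-)^2
\]
is realizable on $[0,1]$.

The field $W^*$ contains the independent linear term $\sqrt{v_0}Z_0=10\sum_ig_is_i$, and $v\le N$. So Lemma~\ref{lem:stable} gives the first two bounds in (\ref{three}) with $a=1$. Given $W^*$, the two maxima have the same law. Hence (\ref{super}) gives $\Phi_N(t)\le CN^{-\zeta}$. Lemma~\ref{lem:mellin} with $T_N=1$ completes the proof.
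\end{proof}

Once an exponent below $1$ is available, the perturbation only has to move the maximizer to a different point, and the argument is shorter.

\begin{proof}[\bf Proof of Proposition~\ref{prop:iterate}]
Give unit weights to $N$ extra terminals $s_1,\dots,s_N$. By assumption, there is a stationary admissible field $X(s,\eta)$ whose variogram, when $R\subset[N]$ and $S\subset V\setminus\{0\}$ are flipped, is
\[
(|R|+t(S))^a+N^{a-1}|R|.
\]
We realize the second term by an independent linear field $\frac12N^{(a-1)/2}\sum_ig_is_i$.

Fix $\eta$ and $S$, and put $t=t(S)$. Write $X(\cdot,\eta)=W+Y$ and $X(\cdot,\eta^S)=W-Y$. By stationarity, $W$ and $Y$ are independent. If $s$ and $s'$ differ on $R$, the covariance of $Y$ is
\[
r(s,s')=\tfrac14\big[(|R|+t)^a-|R|^a\big].
\]
Thus $r(s,s)=t^a/4$, and $r(s,s')\le t/4$ for $s\ne s'$. The law of the increments of $W$ also depends only on $t$. By Lemma~\ref{lem:cone}(3),
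\[
\Phi_N(t)=\E\big(\max(W+Y)-\max(W-Y)\big)^2
\]
is realizable. Lemma~\ref{lem:stable} gives the first two bounds in (\ref{three}).

For the third bound, subtract from $W+Y$ its average over $s$, and write the result as $\sqrt vZ$, where $Z$ has unit variance. Then $v\le N^a$. The linear term shows that $\E\max\sqrt vZ\ge cN^{(1+a)/2}$. So the number $u=\E\max Z/\sqrt v$ satisfies
\[
u\ge cN^{(1-a)/2},\qquad vu^2\ge cN.
\]
Put $T=N^{-(1-a)/4}$ and $A=1/(Tu^2)$, so that $A\le v$ for large $N$. Let $Z^1,Z^2$ be independent copies of $Z$, and let $s^i$ maximize $W+Y+\sqrt AZ^i$.

By Lemma~\ref{lem:level}, $Z^2(s^2)$ has variance at most $1$, and its mean $\mu$ satisfies $1/(2T)\le\mu^2\le1/T$. On the other hand, $Z^2(s^1)$ is standard Gaussian. Chebyshev's inequality gives $\P(s^1=s^2)\le8/\mu^2\le16T$. By Lemma~\ref{lem:super}, for $t\le T$,
\[
\Phi_N(t)\le4\,\E\Var\big(\max(W+Y)\mid W\big)\le C\Big(t+t^aT+\frac1{T^2u^2}\Big)\le CT.
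\]
Since $T=T^aN^{-(1-a)^2/4}$, Lemma~\ref{lem:mellin} applies with $\zeta=(1-a)^2/4$.
\end{proof}

\section{An overlap gap for pair interactions}\label{sec:gap}
The graphs in this section contain $[N]$ as a set of marked vertices. Let $d(\sigma,\sigma')$ be the Hamming distance on $[N]$ between $\sigma$ and the nearer of $\pm\sigma'$. Suppose that the edges are split into blocks $1,\dots,m$, and let $J'$ be an independent copy of $J$. For $0\le t\le m$, we write $J^t$ for the couplings equal to $J'$ on the first $t$ blocks and to $J$ elsewhere.

An algorithm for a sequence of graphs is a sequence of maps $\sigma=\mathcal A_N(J,\omega)$, where $\omega$ is an independent seed. We call it \emph{stable} if for every $\gamma>0$ there is $\theta>0$ with the following property. Resampling the couplings on a set of at most $\theta|E|$ edges changes at most $\gamma N$ output spins with probability $1-o(1)$, uniformly in the set. On the graphs below, an algorithm is stable if each output spin depends only on the couplings within a fixed distance. This covers any fixed number of rounds of message passing or of parallel Glauber dynamics.

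\begin{thm}\label{thm:gap}
There are $\Delta,\vep,\gamma>0$ and, for all large $N$, graphs $G_N$ of maximum degree at most $\Delta$, with $\Theta(N)$ vertices and with edges split into $m=\Theta(N)$ blocks of equal size, such that the following holds with probability tending to one. For all $0\le s,t\le m$, if $\sigma$ is $\vep$-optimal for $J^s$ and $\sigma'$ is $\vep$-optimal for $J^t$, then
\[
d(\sigma,\sigma')\notin[\gamma N,2\gamma N],\qquad\text{and}\qquad d(\sigma,\sigma')>2\gamma N\ \text{ if }(s,t)=(0,m).
\]
Consequently, no stable algorithm returns an $\vep$-optimal configuration with probability tending to one.
\end{thm}

For $\beta>\vep^{-1}\log2$, the Gibbs measure concentrates on $\vep$-optimal configurations. So the absolute overlap of two replicas on $[N]$ also avoids a fixed interval.

We set up the construction in a form that also serves in Section~\ref{sec:hard}. Let $h$ be the binary entropy in bits. Fix $\alpha\in(0,0.01]$, and then $\gamma\in(0,\alpha)$ with $h(2\gamma)\le\alpha$. Fix any $n$ with $2(1-\gamma)^n\le\gamma/2$ and $n^2\gamma^2\ge\log4$. Put
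\[
m=n^2N,\qquad \En=\sqrt{2mN\log2}.
\]
A list $S_1,\dots,S_m$ of $n$-tuples, each with distinct entries in $[N]$, is \emph{good} if the following two conditions hold. Every element of $[N]$ lies in at most $33n^4$ tuples. Whenever $x,x'\in\Sigma_N$ satisfy $d(x,x')\ge\gamma N$, at most $2\gamma m$ tuples have $x_{S_e}=\pm x'_{S_e}$.

\begin{lem}\label{lem:good}
Draw $2m$ independent uniform tuples from $[N]^n$. Delete those with a repeated entry, and those with an entry that occurs in more than $32n^4$ other tuples. For large $N$, with probability at least $1/2$, at least $m$ tuples remain and the first $m$ form a good list.
\end{lem}
\begin{proof}
By Markov's inequality, a given tuple is deleted with probability at most $n^2/N+1/16\le1/8$. So more than $m$ tuples are deleted with probability at most $1/4$. If $d(x,x')\ge\gamma N$, a random tuple has $x_S=\pm x'_S$ with probability at most $2(1-\gamma)^n\le\gamma/2$. By Hoeffding's inequality, this happens more than $2\gamma m$ times with probability at most $e^{-m\gamma^2}\le4^{-N}$. Take a union bound over the $2^N$ coordinatewise products $xx'$.
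\end{proof}

Take the gadget of Theorem~\ref{thm:rem} with $\delta=\alpha/(100n)$. Given a good list, let $G$ consist of $[N]$ and $m$ copies of the gadget, the terminals of the $e$-th copy being the entries of $S_e$. The copies are the blocks. This graph is simple, has bounded degree, and has $C_1N$ vertices for a constant $C_1$. Fix $\vep>0$ with $2\vep|V(G)|\le\alpha\kappa\En$.

We use the coupling of Theorem~\ref{thm:rem} independently in each copy, and define
\[
\G(x)=\sum_{e=1}^mg_e(x_{S_e}),\qquad x\in\Sigma_N .
\]
This Gaussian field has variance $m$. Its covariance is at most $2\gamma m$ when $d(x,x')\ge\gamma N$. Let $\G^t$ be the corresponding field for $J^t$.

\begin{lem}\label{lem:near}
With probability $1-o(1)$, uniformly over good lists, the following holds for all $0\le t\le m$. Every $\sigma$ whose energy under $J^t$ is within $\alpha\kappa\En$ of the maximum satisfies
\[
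\G^t(\sigma|_{[N]})\ge(1-4\alpha)\En .
\]
\end{lem}
\begin{proof}
A greedy choice gives at least $2^{N(1-h(\gamma))-1}$ points of $\Sigma_N$ at mutual distances $d\ge\gamma N$. Slepian's inequality on this set yields
\[
\E\max\G\ge(1-o(1))\sqrt{(1-2\gamma)(1-h(\gamma))}\,\En\ge(1-1.6\alpha)\En
\]
for large $N$. By Gaussian concentration, $\max\G^t\ge(1-2\alpha)\En$ for all $t$, outside an event of exponentially small probability.

Put $\xi_e=\max_\eta|\kappa^{-1}(f_e(\eta)-c_e)-g_e(\eta)|$, and define $\xi'_e$ likewise for $J'$. Since $m\delta\le\alpha\En/100$, the law of large numbers gives $\sum_e(\xi_e+\xi'_e)\le\alpha\En/2$ with probability $1-o(1)$. The maximal energy given $\sigma|_{[N]}=x$ is the sum of the tables at $x$. On the last event, it is within $\alpha\kappa\En/2$ of $\kappa\G^t(x)$ plus a term that does not depend on $x$. The lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:gap}]
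Take $\alpha=0.01$ and any good list. If $d(x,x')\ge\gamma N$, or if $(s,t)=(0,m)$, then $\G^s(x)+\G^t(x')$ has variance at most $2m(1+2\gamma)$. So this sum exceeds $2(1-4\alpha)\En$ with probability at most
\[
2^{-2N(1-4\alpha)^2/(1+2\gamma)}\le2^{-1.8N}.
\]
At most $2^{1.01N+1}$ pairs satisfy $d(x,x')\le2\gamma N$. A union bound over these pairs and over $s,t$, together with Lemma~\ref{lem:near}, proves the first assertion.

The second assertion follows by the interpolation argument of \cite{GS,GJW}. Suppose that a stable algorithm succeeds with probability tending to one. Choose $\theta$ for the present $\gamma$, and put $K=\lceil2/\theta\rceil$. Run the algorithm with a common seed on $J^{\lfloor km/K\rfloor}$ for $0\le k\le K$, and call the outputs $\sigma^k$. With probability $1-o(1)$, all of them are $\vep$-optimal and $d(\sigma^k,\sigma^{k+1})\le\gamma N$ for every $k$. Then $d(\sigma^0,\sigma^k)$ passes from $0$ to a value above $2\gamma N$ in steps of size at most $\gamma N$. It must visit $[\gamma N,2\gamma N]$, which is a contradiction.
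\end{proof}

\section{Average-case hardness of ground states}\label{sec:hard}
Let $x$ be uniform in $\Sigma_N$. A \emph{sample of locality $n$} is a triple $(S,P,P(x_S))$, where $S$ is uniform in $[N]^n$ and $P:\Sigma_n\to\{-1,1\}$ is an independent, uniformly random function. A list of samples that are independent given $x$ describes Goldreich's function \cite{Go} and its value at $x$, with a fresh random predicate for each output bit.

\begin{hyp}\label{hyp}
There is $c_0>0$ such that the following holds for infinitely many $n$. For all large $N$, no randomized circuit of size $2^{c_0N}$ recovers $x$ from $2n^2N$ samples of locality $n$ with probability at least $2^{-c_0N}$.
\end{hyp}

This is an exponential form of Goldreich's conjecture. See \cite{AIK} for the one-wayness of random functions of constant locality, and \cite{Ap} for exponential hardness assumptions on local functions. The attack of \cite{BQ} needs the number of outputs per input to be large in terms of the correlation of the predicate with one or two inputs. For random predicates these correlations are of order $2^{-n/2}$.

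In the theorem below, a circuit reads the graph and the couplings. Each coupling is truncated to a number of bits that is at most a fixed multiple of the logarithm of the number of vertices. Success probabilities refer to the i.i.d.\ couplings and to the randomness of the circuit.

\begin{thm}\label{thm:hard}
Assume Hypothesis~\ref{hyp}.

{\rm(1)} For every $\nu$ there are $\Delta,\vep,c>0$ such that, for all large $M$, no circuit of size $2^{cM}$ finds an $\vep$-optimal configuration with probability at least $1/2$ on every graph with $M$ vertices and maximum degree at most $\Delta$.

{\rm(2)} For standard Gaussian couplings there is $c>0$ such that, for all large $L$, no circuit of size $2^{cL^2}$ finds a ground state with probability at least $1/2$ on every subgraph of the nearest-neighbor lattice $\{1,\dots,L\}^3$.
\end{thm}

Dynamic programming over the layers of the cube finds a ground state in $2^{O(L^2)}$ operations, so (2) is sharp up to the value of $c$.

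\begin{proof}[\bf Proof]
We turn the samples into a spin glass in which $x$ is planted at the level of the ground-state energy. A change of measure then shows that a solver for i.i.d.\ couplings returns $x$ too often. This use of planting is in the spirit of \cite{JP}. We take the construction of Section~\ref{sec:gap}, with $\alpha<c_0/10$ and with a large $n$ supplied by the hypothesis.

\step{1} We generate the planted tables. Let $\tilde y$ denote $y$ clipped to $[-n^{2/3},n^{2/3}]$, and let $g$ be standard Gaussian with density $\varphi$. Put
\[
\mu=\frac{\sqrt{2\log2}}{n},\qquad \Lambda(y)=\frac{e^{\mu\tilde y}}{\E e^{\mu\tilde g}}.
\]
By symmetry, $\E e^{\mu\tilde g}\le\E\cosh(\mu g)=e^{\mu^2/2}$. We take $n$ so large that
\begin{equation}\label{clip}
\sup_y|\Lambda(y)-1|\le1/2,\qquad 2^n\,\E|g-\tilde g|\le\alpha/(2n).
\end{equation}

Apply the procedure of Lemma~\ref{lem:good} to the tuples of the $2m$ samples. Condition on the tuples, and suppose that the resulting list is good. For the retained samples put $Q_e=P_e(x_{S_e})P_e$. Given $x$, the function $Q_e$ is uniform subject to $Q_e(x_{S_e})=1$. Independently for each $e$ and each pair $\{\eta,-\eta\}$, draw $g_e(\eta)$ from the probability density
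\[
\varphi(y)\big[1+\big(Q_e(\eta)+Q_e(-\eta)\big)\big(\Lambda(y)-1\big)\big].
\]
Given $x$, the sum $Q_e(\eta)+Q_e(-\eta)$ has mean $1$ for the pair containing $x_{S_e}$ and mean $0$ for all other pairs. These sums are independent. Hence, given $x$, the tables $(g_e)$ have density
\[
\Lambda_x=\prod_{e=1}^m\Lambda\big(g_e(x_{S_e})\big)
\]
with respect to the law $\P_0$ under which all entries are independent standard Gaussians.

Finally, draw the couplings of the $e$-th gadget from their conditional law given $g_e$, under the coupling of Theorem~\ref{thm:rem}. Under $\P_0$ the couplings of $G$ are then i.i.d.\ with law $\nu$.

\step{2} Suppose that a solver, run on $G$, returns a configuration within $\alpha\kappa\En$ of the maximum with $\P_0$-probability at least $1/2-o(1)$. Let $\hat x$ be the restriction of its output to $[N]$. By (\ref{clip}) and the law of large numbers, $\sum_e\max_\eta|g_e(\eta)-\tilde g_e(\eta)|\le\alpha\En$ with $\P_0$-probability $1-o(1)$. Note that $\mu\En=2N\log2$ and $m\mu^2/2=N\log2$. So Lemma~\ref{lem:near} shows that, with $\P_0$-probability at least $1/2-o(1)$,
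\[
\log\Lambda_{\hat x}\ge\mu(1-5\alpha)\En-m\mu^2/2=(1-10\alpha)N\log2 .
\]
In the planted experiment, therefore, the probability that $\hat x=x$ is
\[
2^{-N}\sum_{x\in\Sigma_N}\E_0\big[\Lambda_x\mathbf 1_{\{\hat x=x\}}\big]=2^{-N}\E_0\Lambda_{\hat x}\ge\tfrac13\,2^{-10\alpha N}.
\]

The passage from $Q_e$ to the truncated couplings of one gadget is a Markov kernel with $o(N)$ input and output bits. It can be tabulated by a circuit of size $2^{o(N)}$, up to an error $4^{-N}$ in total variation. The list is good with probability at least $1/2$, and $10\alpha<c_0$. So a solver of size $2^{c_0N/2}$ would contradict Hypothesis~\ref{hyp}. Taking $N=\lfloor M/C_1\rfloor$ and adding isolated vertices proves (1).

\step{3} For (2), use the graph $G$ built for the Laplace law $\nu(dy)=\frac12e^{-|y|}dy$. We draw it in a cube of side $O(\sqrt N)$, as in \cite{KB}. Each vertex $v$ will become a path $\Pi_v$ of bounded length. Each edge $uv$ will become a path of length $\ell$ or $\ell+1$ from $\Pi_u$ to $\Pi_v$, where $\ell\asymp\sqrt N$. All these paths are disjoint except at their ends.

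Take a $k\times k$ array of ports with spacing $4$ in the bottom face, where $k\asymp\sqrt N$ is a multiple of $2\Delta$. Give each vertex $\Delta$ consecutive ports in a row, joined by a straight path $\Pi_v$. Give each half-edge its own port. We route the half-edges upward so that the two halves of every edge arrive at adjacent positions.

By Hall's theorem, any permutation of the array is a product of three permutations that preserve rows, columns and rows, respectively. By odd--even transposition sorting, each of these is a product of $k$ rounds of disjoint adjacent transpositions (see \cite{Le} for both facts). One round is realized by disjoint paths in a slab of bounded height. Thus the routing takes height and length $O(k)$. Finally, continue the two halves of each edge vertically and join them, at a height chosen to make the total length $\ell$ or $\ell+1$. This drawing can be computed in polynomial time.

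\step{4} Put standard Gaussian couplings on the drawing. Sample those on the paths $\Pi_v$ first. After a gauge transformation we may assume that they are positive. Let $b_v$ be the least coupling on $\Pi_v$.

Maximizing over the interior spins of the path that represents $uv$ leaves a constant plus an effective coupling $J^*_{uv}$ between its ends. This coupling is the product of the signs along the path times the least absolute value. The variable $\ell\sqrt{2/\pi}\,J^*_{uv}$ has bounded second moment and converges in law to $\nu$. So we can couple the path with a variable $J_{uv}$ of law $\nu$ in such a way that
\[
\E\big|\ell\sqrt{2/\pi}\,J^*_{uv}-J_{uv}\big|=o(1).
\]
In the reduction, we draw each path from its conditional law given the coupling $J_{uv}$ of Step~1. Under $\P_0$, the couplings on the drawing are then i.i.d.\ standard Gaussian.

For a configuration on the drawing, let $z_v$ be the first spin of $\Pi_v$, and put $B_v=\sum_{u\sim v}|J^*_{uv}|$. If the spins on $\Pi_v$ are not all equal, the energy loses at least $2b_v$ there and gains at most $2B_v$ on the attached paths. So the energy is at most
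\[
C_0+\sum_{uv}J^*_{uv}z_uz_v+2\sum_v(B_v-b_v)_+ ,
\]
where $C_0$ does not depend on the configuration. Conversely, the value $C_0+\sum_{uv}J^*_{uv}z_uz_v$ is attained for every $z$.

Under $\P_0$, the variable $b_v$ is independent of $B_v$ and has a bounded density. Hence $\E_0(B_v-b_v)_+\le C\,\E_0B_v^2=O(\ell^{-2})$. It follows that, with $\P_0$-probability $1-o(1)$, every ground state of the drawing gives a $z$ with
\[
H_G(z)\ge\max H_G-o(N).
\]
A ground-state solver for the drawing is thus a solver as in Step~2. The paths of one gadget are described by $O(\sqrt N\log N)=o(N)$ bits, so the sampling can be tabulated as before. Choosing $N\asymp L^2$ proves (2).
\end{proof}

\section{Maxima of stationary Gaussian fields}\label{sec:gauss}
All fields in this section are centered Gaussian fields on $\Sigma_N$. In the first two lemmas we assume that all increments of $X$ have positive variance, so that maximizers are almost surely unique.

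The concavity used in the first lemma is due to H.-B.~Chen, Ho and Issa \cite[Proposition~5.5]{CHI}, and we include a short proof. The variance bound uses the log-concavity of the disorder given the configuration, as in \cite{BM}.

\begin{lem}\label{lem:level}
Let $X=X_0+\sqrt vZ$, where $v>0$, the fields $X_0$ and $Z$ are independent and stationary, and $Z$ has unit variance. Let $s^*$ maximize $X$, and put $u=\E Z(s^*)/\sqrt v$. Let $Z'$ be an independent copy of $Z$, let $A>0$, and let $s'$ maximize $X+\sqrt AZ'$. Then
\[
\E\max(X+\sqrt AZ')-\E\max X\le Au/2,\qquad \Var Z'(s')\le1.
\]
If $A\le v$, then also $\sqrt{A/2}\,u\le\E Z'(s')\le\sqrt A\,u$.
\end{lem}
\begin{proof}
We first show that $F(w)=\E\max(X_0+\sqrt wZ)$ is concave. By stationarity, $X_0+\sqrt wZ$ has the law of $\sum_{I\subset[N]}J_Is_I$. Here $s_I=\prod_{i\in I}s_i$, and the $J_I$ are independent centered Gaussian variables with variances $b_I+wa_I$.

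By scaling and a zero-temperature limit, it suffices to treat $\E\psi(J)$, where $\psi(J)=\log\sum_s\exp\sum_IJ_Is_I$. Let $p_J$ be the corresponding Gibbs measure. Then
\[
\partial_I\partial_K\psi=\tfrac12\sum_{s,s'}p_J(s)p_J(s')(s_I-s'_I)(s_K-s'_K).
\]
By the heat equation,
\[
\frac{d^2}{dw^2}\E\psi(J)=\frac14\sum_{I,K}a_Ia_K\,\E\partial_I^2\partial_K^2\psi
=\frac18\sum_{s,s'}\frac{d^2}{dt^2}\Big|_{t=0}\E\big[p_{J+ty}(s)\,p_{J+ty}(s')\big],
\]
where $y_I=a_I(s_I-s'_I)$. The last expectation is log-concave in $t$ by Pr\'ekopa's theorem, because $\psi$ is convex. It is also even in $t$. Indeed, the map $J_I\mapsto s_Is'_IJ_I$ preserves the law of $J$, exchanges $p_J(s)$ with $p_J(s')$, and reverses $y$. So its second derivative at $0$ is nonpositive, and $F$ is concave.

Let $e(w)$ be the mean of $Z$ at the maximizer of $X_0+\sqrt wZ$, so that $F'(w)=e(w)/(2\sqrt w)$. Concavity gives the first inequality of the lemma and shows that $e(w)/\sqrt w$ is nonincreasing. Since $F$ is convex in $\sqrt w$, the function $e$ is nondecreasing. Conditioning on $X_0$ and $\sqrt vZ+\sqrt AZ'$ gives
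\[
\E Z'(s')=\sqrt{A/(v+A)}\;e(v+A).
\]
The two bounds on $\E Z'(s')$ follow from $e(v)=\sqrt v\,u$.

By stationarity, $Z'(s')$ has the law of $Z'(\mathbf 1)$ conditioned on $s'=\mathbf 1$. This event is a convex cone in the underlying standard Gaussian variables. By the Brascamp--Lieb inequality \cite{BL}, conditioning a Gaussian vector on a convex set does not increase the variance of a linear functional. Hence $\Var Z'(s')\le1$.
\end{proof}

\begin{lem}\label{lem:super}
Let $X=W+Y$, where $W$ and $Y$ are independent and $Y$ has covariance $r$. Let $Z^1,Z^2$ be i.i.d.\ fields independent of $(W,Y)$, and let $s^i$ maximize $X+Z^i$. Then
\[
\E\Var(\max X\mid W)\le2\,\E r(s^1,s^2)+2\,\E Z^1(s^1)^2 .
\]
\end{lem}
\begin{proof}
Put $\widetilde M=\E[\max(X+Z^1)\mid X]$. By Jensen's inequality and the definition of $s^1$,
\[
0\le\widetilde M-\max X\le\E[Z^1(s^1)\mid X].
\]
Write $Y(s)=y_s\cdot g$ with a standard Gaussian vector $g$. The gradient of $\widetilde M$ in $g$ is $\E[y_{s^1}\mid X]$, whose squared norm has mean $\E r(s^1,s^2)$. The Gaussian Poincar\'e inequality gives $\E\Var(\widetilde M\mid W)\le\E r(s^1,s^2)$. The lemma follows from these two bounds.
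\end{proof}

The last lemma rests on the isolation argument of \cite{MVV}.

\begin{lem}\label{lem:stable}
Let $X=X_0+\sqrt\rho\sum_ig_is_i$, where $\rho>0$ and the $g_i$ are standard Gaussian. Let $Y$ have constant variance $w$, and assume that $X_0$, $Y$ and the $g_i$ are independent. Put $\Theta=\max(X+Y)-\max(X-Y)$. Then $\E\Theta^2\le4w$. Moreover, for a universal $c>0$, we have $\E\Theta^2\ge cw$ whenever $w\le c\rho N^{-3}$.
\end{lem}
\begin{proof}
Given $X$, the two maxima have the same law and variance at most $w$. This proves the upper bound.

Suppose that the two largest values of $X$ are within $y$ of each other. Then, for some $i$, the maxima of $X$ over $\{s_i=1\}$ and over $\{s_i=-1\}$ are within $y$ of each other. Their difference is $2\sqrt\rho\,g_i$ plus a variable independent of $g_i$. So this event has probability at most $Ny/\sqrt\rho$. Take $y=\sqrt\rho/(8N)$.

We have $\E\max|Y|\le2\sqrt{wN}$. So for small $c$, the bound $2\max|Y|<y$ holds with probability at least $7/8$. With probability at least $3/4$, therefore, the maximizer $s^*$ of $X$ also maximizes $X\pm Y$, and $\Theta=2Y(s^*)$. Since $Y(s^*)$ is Gaussian with variance $w$, the lower bound follows.
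\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ap} B.~Applebaum. Exponentially-hard gap-CSP and local PRG via local hardcore functions. FOCS 2017; ECCC TR17-063.
\bibitem{AIK} B.~Applebaum, Y.~Ishai and E.~Kushilevitz. Minimizing locality of one-way functions via semi-private randomized encodings. ECCC TR15-045.
\bibitem{AL} P.~M.~Aronow and P.~Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442.
\bibitem{AC} A.~Auffinger and W.-K.~Chen. Universality of chaos and ultrametricity in mixed $p$-spin models. \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{Ba} F.~Barahona. On the computational complexity of Ising spin glass models. \emph{J. Phys. A} 15 (1982).
\bibitem{BQ} A.~Bogdanov and Y.~Qiao. On the security of Goldreich's one-way function. \emph{Comput. Complexity} 21 (2012).
\bibitem{BM} J.~Boursier and J.-C.~Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350.
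\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22 (1976).
\bibitem{CH} P.~Carmona and Y.~Hu. Universality in Sherrington--Kirkpatrick's spin glass model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42 (2006).
\bibitem{C05} S.~Chatterjee. A simple invariance theorem. arXiv:math/0508213.
\bibitem{C14} S.~Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.
\bibitem{HBC} H.-B.~Chen. FRSB in the SK spin glass: convergence to full-interval support at zero temperature. arXiv:2607.18032.
\bibitem{CHI} H.-B.~Chen, F.-H.~Ho and V.~Issa. Free energy of non-convex vector spin glasses. arXiv:2610.18744.
\bibitem{CGPR} W.-K.~Chen, D.~Gamarnik, D.~Panchenko and M.~Rahman. Suboptimality of local algorithms for a class of max-cut problems. \emph{Ann. Probab.} 47 (2019).
\bibitem{YTC} Y.-T.~Chen. Universality of Ghirlanda--Guerra identities and spin distributions in mixed $p$-spin models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 55 (2019).
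\bibitem{DC} G.~De las Cuevas and T.~S.~Cubitt. Simple universal models capture all classical spin physics. \emph{Science} 351 (2016).
\bibitem{De} B.~Derrida. Random-energy model: an exactly solvable model of disordered systems. \emph{Phys. Rev. B} 24 (1981).
\bibitem{DEZ} J.~Ding, R.~Eldan and A.~Zhai. On multiple peaks and moderate deviations for the supremum of a Gaussian field. \emph{Ann. Probab.} 43 (2015).
\bibitem{EMS} A.~El Alaoui, A.~Montanari and M.~Sellke. Local algorithms for maximum cut and minimum bisection on locally treelike regular graphs of large degree. \emph{Random Structures Algorithms} 63 (2023).
\bibitem{GJW} D.~Gamarnik, A.~Jagannath and A.~S.~Wein. Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics. \emph{SIAM J. Comput.} 53 (2024).
\bibitem{GS} D.~Gamarnik and M.~Sudan. Limits of local algorithms over sparse random graphs. \emph{Ann. Probab.} 45 (2017).
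\bibitem{Go} O.~Goldreich. Candidate one-way functions based on expander graphs. ECCC TR00-090.
\bibitem{HCKO} D.~Herman, S.~Chakrabarti, J.~L.~Kim and G.~Ozgul. A fully polynomial approximation algorithm for the Sherrington--Kirkpatrick model. arXiv:2611.05446.
\bibitem{JP} A.~Juels and M.~Peinado. Hiding cliques for cryptographic security. \emph{Des. Codes Cryptogr.} 20 (2000).
\bibitem{KB} A.~N.~Kolmogorov and Ya.~M.~Barzdin. On the realization of networks in three-dimensional space. \emph{Problemy Kibernet.} 19 (1967).
\bibitem{Le} F.~T.~Leighton. \emph{Introduction to Parallel Algorithms and Architectures}. Morgan Kaufmann, 1992.
\bibitem{Lo} P.~Lopatto. Full replica symmetry breaking in the Sherrington--Kirkpatrick model. arXiv:2607.11756.
\bibitem{Mo} A.~Montanari. Optimization of the Sherrington--Kirkpatrick Hamiltonian. FOCS 2019.
\bibitem{MVV} K.~Mulmuley, U.~V.~Vazirani and V.~V.~Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7 (1987).
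\bibitem{OA} OpenAI. Full support of the zero-temperature Sherrington--Kirkpatrick order parameter. Preprint, github.com/openai/math, 2026.
\bibitem{Po} B.~Poole, S.~Lahiri, M.~Raghu, J.~Sohl-Dickstein and S.~Ganguli. Exponential expressivity in deep neural networks through transient chaos. NeurIPS 2016.
\end{thebibliography}
\end{document}
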